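\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathscr F}
\newcommand{\hf}{\tfrac12}

\begin{document}
\title{Central values of derivatives of cubic Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ run over the primitive cubic Dirichlet characters, ordered by conductor, and let $\Lambda(s,\chi)$ be the completed $L$-function. We prove unconditionally that, for every $k\ge1$, a positive proportion of the values $\Lambda^{(k)}(\hf,\chi)$ are non-zero, and that the proportion tends to $1$ with $k$. In particular, $L(s,\chi)$ has at most a simple zero at $s=\hf$ for a positive proportion of cubic characters. We also show that all moments of the order of vanishing at $s=\hf$ are bounded.
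\end{abstract}
\maketitle

\section{Introduction \& Statement of the Main Results}

No Dirichlet $L$-function is expected to vanish at the central point. Most unconditional results in this direction come from the mollifier method. For the primitive characters to a large modulus, Iwaniec and Sarnak \cite{IS} obtained the proportion of non-vanishing $1/3$. This has been raised to $3/8$ by Durkan and Pearce-Crump \cite{DP}, and to $5/13$ for prime moduli by Khan, Mili\'cevi\'c and Ngo \cite{KMN}. For quadratic characters, Soundararajan \cite{S} obtained $7/8$.

More is known about derivatives. Michel and VanderKam \cite{MV} proved that $\Lambda^{(k)}(\hf,\chi)\ne0$ for a proportion of the characters modulo $q$ that approaches $2/3$ as $k$ grows. Bui and Milinovich \cite{BM} proved that $L^{(k)}(\hf,\chi)\neq0$ for a proportion that approaches $1$.

These arguments all need an asymptotic formula with a power saving for a twisted second moment. No such formula is known for cubic characters, which form the next family after the quadratic ones. Let $\FF(Q)$ be the set of primitive cubic characters of conductor at most $Q$, so that $|\FF(Q)|\asymp Q$. Baier and Young \cite{BY} bounded the second moment by $Q^{6/5+\varepsilon}$ and found $\gg Q^{6/7-\varepsilon}$ non-zero central values.

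Positive proportions have since been obtained in neighboring settings: over function fields \cite{DFL}, and for Hecke characters over number fields that contain the relevant roots of unity \cite{DFDS,DIPP} (see also \cite{dF}). Over $\mathbb Q$, the positive proportion of Gao and Zhao \cite{GZ} and the one-level density of Cho and Park \cite{CP} assume the Generalized Riemann Hypothesis.\footnote{A proof of this hypothesis for Dirichlet $L$-functions was announced by Alp\"oge in November 2026. We have not examined it. We use neither that announcement nor the recent zero-free half-planes.} We know of no unconditional result in the literature that bounds the order of vanishing by a constant for a positive proportion of $\FF(Q)$.

\begin{theorem}\label{th1}
For each integer $k\ge1$ there is a constant $P_k>0$ such that, for all sufficiently large $Q$,
\[
\#\{\chi\in\FF(Q):\ \Lambda^{(k)}(\hf,\chi)\ne0\}\ \ge\ P_k\,|\FF(Q)|.
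\]
The constants can be chosen so that $P_k\to1$ as $k\to\infty$.
\end{theorem}

The case $k=1$ shows that a positive proportion of cubic Dirichlet $L$-functions have at most a simple zero at $s=\hf$. Our second result is uniform in $k$.

\begin{theorem}\label{th2}
There is an absolute constant $c>0$ such that, for all $k\geq1$ and $Q\ge1$,
\[
\#\{\chi\in\FF(Q):\ \operatorname{ord}_{s=1/2}L(s,\chi)\ge k\}\ \ll\ Q\exp(-ck^{1/5}).
\]
\end{theorem}

Thus every moment of the order of vanishing is bounded on $\FF(Q)$. The same holds for the Dedekind zeta-functions of cyclic cubic fields, ordered by discriminant.

Three ideas enter the proofs.
\begin{enumerate}
\item Poisson summation takes the cubic family to itself. We use this to bound the second moment by $Q(\log Q)^{1+\varepsilon}$, after first enlarging the family so that the dual family is smaller. This device was used for quadratic characters by Heath-Brown \cite{HB}, and by Li \cite{Li} in the form closest to ours.
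\item The terms of the approximate functional equation near $n=Q^{1/2-u}$ can only be mollified to length $Q^{cu}$. We give each range its own mollifier. The mollifiers are products in the manner of Harper \cite{Ha} and of Radziwi\l\l\ and Soundararajan \cite{RS}, so they can be compared with each other.
\item In $\Lambda^{(k)}(\hf,\chi)$ these terms have weight $u^k$, which pays for the comparison. Such damping is familiar from moments of derivatives of quadratic twists \cite{Pe}. Compare also the work on their mean analytic rank in \cite{OAI}.
\end{enumerate}
There is no damping when $k=0$. We therefore fall short of a positive proportion for $L(\hf,\chi)$ itself.

\subsection{Notation \& Conventions}

The parameter $Q$ is large, $\ell=\log Q$ and $\sigma=1/\ell$. The positive constants $c,C,\varepsilon$ may change from line to line, and $\varepsilon$ is arbitrarily small. The letter $p$ denotes a prime other than $3$.

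A cubic character $\chi$ of conductor $q$ is even, so
\[
\Lambda(s,\chi):=(q/\pi)^{s/2}\Gamma(s/2)L(s,\chi)=\varepsilon_\chi\Lambda(1-s,\overline\chi),\qquad \varepsilon_\chi=\tau(\chi)q^{-1/2}.
\]

Let $\omega=e^{2\pi i/3}$ and $\OO=\mathbb Z[\omega]$. For $\alpha\in\OO$ and a positive integer $m$ prime to $3$, put $\chi_\alpha(m)=(\frac{\alpha}{m})_3$. We use the following consequences of cubic reciprocity (see \cite[\S2]{BY}). The character $\chi_\alpha$ is principal if $\alpha$ is a non-zero rational integer or $\sqrt{-3}$, and $\chi_\omega$ has conductor $9$. If $p=\pi\overline\pi$ with $\pi\equiv1\pmod 3$, then $\chi_\pi$ and $\chi_{\overline\pi}$ are the two cubic characters modulo $p$.

Hence each $\chi\in\FF(Q)$ agrees away from $3$ with $\chi_{\alpha}$, where $\alpha=\alpha_\chi=\omega^in$ and $|\alpha|^2\le Q$. Here $n\equiv1\pmod3$ is squarefree and has no rational prime factor. When $i=0$ we have $\varepsilon_\chi=g(n)/|n|$, where
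\[
g(n)=\sum_{d\ (\mathrm{mod}\ n)}\Big(\frac dn\Big)_3e^{2\pi i\operatorname{Tr}(d/n)},\qquad g(n)^3=\mu(n)n^2\overline n .
\]
By the twisted multiplicativity of Gauss sums it follows that, for every $i$,
\begin{equation}\label{root}
\varepsilon_\chi^6=c_i\,\alpha_\chi/\overline{\alpha_\chi},\qquad\text{with $c_i$ depending only on $i$}.
\end{equation}

\section{The Mollified Moments}

Our starting point is a bound for the second moment.

\begin{proposition}\label{prop1}
For real $t$ we have
\[
\sum_{\chi\in\FF(Q)}|L(\hf+\sigma+it,\chi)|^2\ll_\varepsilon Q\,\ell^{1+\varepsilon}(1+|t|)^4 .
\]
\end{proposition}

It is convenient to give our characters random values at the ramified primes. Let $\Omega=\prod_p\{1,\omega,\omega^2\}$, with Haar mean $\E_\Omega$ and $L^2$-norm $\|\cdot\|_\Omega$. We regard $x\in\Omega$ as a completely multiplicative function with $x(3)=0$, and put $L(s,x)=\sum x(n)n^{-s}$.

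The characters of $\Omega$ are the functions $x(b_1)\overline{x(b_2)}$ with $b_1b_2$ squarefree and prime to $3$. A function on $\Omega$ has \emph{level} $Y$ if it is a linear combination of characters with $b_1b_2\le Y$. Levels multiply when functions are multiplied. If $\Phi$ has level $Y$, then Cauchy's inequality gives
\begin{equation}\label{wiener}
\sum_{b_1,b_2}|\widehat\Phi(b_1,b_2)|\le Y\|\Phi\|_\Omega .
\end{equation}

For $\alpha\in\OO$ we define a random point $x_\alpha\in\Omega$. We set $x_\alpha(p)=\chi_\alpha(p)$ if $p\nmid|\alpha|^2$, and choose the other coordinates independently and uniformly. If $\E^*$ is the mean over these choices, then
\begin{equation}\label{star}
\E^*\,x_\alpha(b_1)\overline{x_\alpha(b_2)}=\chi_\alpha(b_1)\overline{\chi_\alpha(b_2)}.
\end{equation}
We write $x_\chi=x_{\alpha_\chi}$. The symbols $\E$ and $\PP$ refer to a uniformly chosen $\chi\in\FF(Q)$, together with the random coordinates of $x_\chi$.

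The mollifier depends on a shift $\delta=a/\ell$, where $0\le a\le\ell/100$. Put
\[
y_j=Q^{e^{-j}},\qquad \kappa_j=2\lceil e^{j/4}\rceil,\qquad u_j=100e^{-3j/4}.
\]
Let $J^*$ be the largest $j$ with $u_j\ge\ell^{-9/10}$, and let $J\le J^*$ be an integer with $u_J\le1/100$. With $E_\kappa(z)=\sum_{\nu<\kappa}z^\nu/\nu!$, define
\[
S_j(x)=\sum_{y_{j+1}<p\le y_j}\log\Big(1-\frac{x(p)}{p^{1/2+\delta}}\Big),\qquad M_j(x)=\prod_{i\ge j}E_{\kappa_i}(S_i(x)).
\]
Then $M_j$ has level $Y_j:=\prod_{i\ge j}y_i^{\kappa_i}\le Q^{u_j/12}$.

For a function $h$ on $\mathbb R$ put
\[
D_h(x)=\sum_n\frac{x(n)}{\sqrt n}\,h\Big(\frac{\log n}{\ell}\Big),\qquad \widehat h(\xi)=\int h(v)e^{(1+i\xi)v}\,dv,
\]
\[
\mathcal J_j(h)=\iint|\widehat h(\xi_1)\widehat h(\xi_2)|\,\frac{(1+u_j|\xi_1|)^6(1+u_j|\xi_2|)^6}{1+|\xi_1-\xi_2|}\,d\xi_1d\xi_2 .
\]

\begin{proposition}\label{prop2}
Let $J\le j\le J^*$, and let $h\in C^{10}(\mathbb R)$ be supported in $[-1,\hf-u_j]$. Then
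\[
\sum_{|\alpha|^2\le Q}\E^*|D_h(x_\alpha)M_j(x_\alpha)|^2\ll Q\,(1+a)^4e^{j}\mathcal J_j(h).
\]
\end{proposition}

For the first moments, fix a non-zero smooth function $w$ supported in $[\hf,1]$, with $0\le w\le1$. Fix also a squarefree integer $\Pi$ prime to $3$. Let $\sum'$ denote a sum over the $n\in\OO$ with $n\equiv1\pmod3$ and $(n,\Pi)=1$, weighted by $w(|n|^2/Q)$.

\begin{proposition}\label{prop3}
Let $a=0$ and let $J$ be fixed. Suppose that $h\in C^{10}(\mathbb R)$ is supported in $[-1,\hf-u_J]$ and that $\widehat h(\xi)\ll(1+|\xi|)^{-2}$. Then, as $Q\to\infty$,
\[
{\sum_n}'\,\E^*D_h(x_n)M_J(x_n)=\big(h(0)+O(e^{-\kappa_J})+o(1)\big){\sum_n}'\,1,
\]
where the $O$-constant depends only on the constant in the bound for $\widehat h$. Moreover, for $i=0,1,2$,
\[
{\sum_n}'\,\frac{g(n)}{|n|}\Big(\frac3n\Big)_3^i\,\E^*\overline{D_h(x_n)}M_J(x_n)=o(Q).
\]
\end{proposition}

\section{Some Preliminary Results}

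Fix $F\ge0$ such that $F(|z|^2)$ is a Schwartz function on $\mathbb C$, $F\ge1$ on $[0,1]$, and
\[
\check F(|z'|^2):=\frac2{\sqrt3}\int_{\mathbb C}F(|z|^2)e^{-2\pi i\operatorname{Tr}(zz'/\sqrt{-3})}\,dz
\]
vanishes for $|z'|\ge1$. We may take a multiple of the square of the Fourier transform of a narrow radial bump.

\begin{lemma}\label{poisson}
If $\Phi$ has finite level and $X>1$, then
\[
\sum_{\alpha\in\OO}F\Big(\frac{|\alpha|^2}X\Big)\E^*\Phi(x_\alpha)=X\sum_{\beta\in\OO}\sum_{b_1,b_2}\frac{\widehat\Phi(b_1,b_2)}{b_1b_2}\,\overline{\chi_\beta(b_1)}\chi_\beta(b_2)\,\check F\Big(\frac{X|\beta|^2}{(b_1b_2)^2}\Big).
\]
The term $\beta=0$ equals $X\check F(0)\E_\Omega\Phi$.
\end{lemma}

\begin{proof}
The right-hand side of \eqref{star} is a primitive character $\psi(\alpha)$ of $\OO$ modulo $b=b_1b_2$, and it is trivial on rational integers prime to $b$. By Poisson summation it suffices to show that
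\[
\sum_{\alpha\ (\mathrm{mod}\ b)}\psi(\alpha)e^{2\pi i\operatorname{Tr}(\alpha/(b\sqrt{-3}))}=b.
\]
The Chinese Remainder Theorem reduces this to $b=p$. Replace $\alpha$ by $r\alpha$ and average over $r\in\mathbb F_p^\times$. Since $\operatorname{Tr}((u+v\omega)/\sqrt{-3})=v$ and $\psi$ is non-trivial, the sum becomes $\frac p{p-1}\sum_{u\in\mathbb F_p}\psi(u)=p$.
\end{proof}

Taking $X=Q$, we see that
\begin{equation}\label{short}
\sum_{|\alpha|^2\le Q}\E^*\Phi(x_\alpha)\ll Q\,\E_\Omega\Phi\qquad\text{if $\Phi\ge0$ has level $\sqrt Q$.}
\end{equation}
Poisson summation also gives the following. Fix $\eta>0$ and $G\in C_c^\infty(\mathbb C)$. If $\psi$ is bounded by $1$ and periodic modulo an integer $b\le Q^{1/2-\eta}$, with mean value $\langle\psi\rangle$, then
\begin{equation}\label{periodic}
\sum_{\alpha\in\OO}\psi(\alpha)G(\alpha/\sqrt Q)=\tfrac{2}{\sqrt3}\,Q\,\langle\psi\rangle\int_{\mathbb C}G+O(Q^{-10}).
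\end{equation}

\begin{lemma}\label{inflate}
For $\Phi\ge0$, $R\ge1$ and $P\ge2$ we have
\[
\sum_{\chi\in\FF(R)}\E^*\Phi(x_\chi)\ll\frac{\log P}P\sum_{\alpha\in\OO}F\Big(\frac{|\alpha|^2}{RP^2}\Big)\E^*\Phi(x_\alpha).
\]
\end{lemma}

\begin{proof}
The elements $p\alpha_\chi$ with $p\le P$ and $\chi\in\FF(R)$ are distinct. The point $x_{p\alpha}$ is obtained from $x_\alpha$ by making the coordinate at $p$ random. Hence $\E^*\Phi(x_{p\alpha})\ge\frac13\E^*\Phi(x_\alpha)$.
\end{proof}

Define
\[
\mathcal B=1+\sup_{1\le R\le Q,\ t\in\mathbb R}\ \frac1{R(1+|t|)^4}\sum_{\chi\in\FF(R)}|L(\hf+\sigma+it,\chi)|^2 .
\]
This is finite by the convexity bound $|L(\hf+\sigma+it,\chi)|^2\ll(q(1+|t|))^{1/2+\varepsilon}$. For real $\tau$ put
\[
Z_\tau(s,\psi)=L(s-2i\tau,\psi)\,\frac{L(2s-2i\tau,\overline\psi)}{L(2s-4i\tau,\overline\psi)}.
\]

\begin{lemma}\label{Zmean}
For $R\le Q$ we have
\[
\sum_{\psi\in\FF(R)}|Z_\tau(\hf+\sigma+it,\psi)|^2\ll\ell^\varepsilon\mathcal B R\,(1+|t|)^4(1+|\tau|)^4 .
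\]
\end{lemma}

\begin{proof}
A cubic character is not real, so $|L(s,\psi)|^{\pm1}\ll\log(q(|s|+2))$ for $\operatorname{Re}s\ge1$, by \cite[Theorem 11.4]{MoV}. With the convexity bound, this settles the case $4(|t|+|\tau|)\ge R$. It also allows us to discard any $O(R^{1/4})$ characters.

By \cite[Theorem 12.2]{Mo}, the primitive $L$-functions of conductor at most $R$ have in total $\ll(R^2T)^{3(1-\theta)}(\log RT)^{14}$ zeros with real part at least $\theta$ and height at most $T$. So all but $O(R^{1/4})$ of them have no zero with $\operatorname{Re}s\ge\frac{49}{50}$ and $|\operatorname{Im}s|\le2R$. For these we have the standard approximation
\[
\log L(s,\psi)=\sum_{p\le(\log R)^C}\psi(p)p^{-s}+O(1)\qquad(\operatorname{Re}s\ge1,\ |\operatorname{Im}s|\le R);
\]
see \cite[Lemma 8.2]{GS}. The quotient in $Z_\tau$ is then $\ll(\log\ell)^2$, and the lemma follows from the definition of $\mathcal B$.
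\end{proof}

For $V\in C^{10}$ with compact support in $(0,N]$, put $A_V(x)=\sum x(n)n^{-1/2}V(n)$. Let $\widetilde V$ be the Mellin transform of $V$, and put
\[
\mathcal I(V)=\iint|\widetilde V(\sigma+it_1)\widetilde V(\sigma+it_2)|\,\frac{(1+|t_1|)^2(1+|t_2|)^2(1+|t_1-t_2|)^2}{\sigma+|t_1-t_2|}\,dt_1dt_2 .
\]

\begin{lemma}\label{main}
Suppose that $M$ has level $Y$, that $X>1$ and that $9(NY)^4\le QX$. Then
\begin{multline*}
\frac1X\sum_{\alpha\in\OO}F\Big(\frac{|\alpha|^2}X\Big)\E^*|A_V(x_\alpha)M(x_\alpha)|^2\\
\ll\|A_VM\|_\Omega^2+Y^6\|M\|_\Omega^2\Big(\frac N{\sqrt X}\|V\|_\infty^2+\frac{N^2}X\,\ell^\varepsilon\mathcal B\,\mathcal I(V)\Big).
\end{multline*}
\end{lemma}

\begin{proof}
We apply Lemma \ref{poisson}, in which $\beta=0$ gives the first term. By \eqref{wiener}, $|M|^2$ is a combination of characters $\lambda$ of level $Y^2$, with coefficients of total size at most $Y^2\|M\|^2_\Omega$. Fix one such $\lambda$. For $m,n$ prime to $3$, define $b_1,b_2$ by
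\[
x(m)\overline{x(n)}\lambda(x)=x(b_1)\overline{x(b_2)},
\]
and put $b=b_1b_2\le mnY^2$. We must bound $\sum_{\beta\ne0}T_\beta$, where
\[
T_\beta=\sum_{m,n}\frac{V(m)\overline{V(n)}}{\sqrt{mn}}\,\frac{\overline{\chi_\beta(b_1)}\chi_\beta(b_2)}b\,\check F\Big(\frac{X|\beta|^2}{b^2}\Big).
\]
This vanishes unless $|\beta|^2\le H:=(NY)^4/X$.

If $\chi_\beta$ is principal, then $\beta$ is the product of a unit, a power of $\sqrt{-3}$, a rational integer and a cube. There are $O(b/\sqrt X)$ such $\beta\neq0$ with $|\beta|\le b/\sqrt X$. These terms contribute $O(N\|V\|_\infty^2/\sqrt X)$.

Otherwise $\overline{\chi_\beta}$ is induced by some $\psi\in\FF(9H)$, of conductor $q$ say. Write $\check F(y)=\int\Upsilon(\tau)y^{-1/2-i\tau}d\tau$, where $\Upsilon$ is a Schwartz function. Mellin inversion then leads to the series
\[
Z(s_1,s_2)=\sum_{m,n}m^{-s_1}n^{-s_2}b^{2i\tau}\,\overline{\chi_\beta(b_1)}\chi_\beta(b_2),
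\]
which has an Euler product. Let $\operatorname{Re}s_1,\operatorname{Re}s_2>\hf$. If $p\nmid|\beta|^2$ and $\lambda$ does not involve $x(p)$, then the factor at $p$ is
\[
1+p^{2i\tau}\Big(\frac{\psi(p)}{p^{s_1}}+\frac{\overline\psi(p)}{p^{s_2}}+\frac{\overline\psi(p)}{p^{2s_1}}+\frac{\psi(p)}{p^{2s_2}}\Big)+\frac1{p^{s_1+s_2}}+O(p^{-3/2}).
\]
If instead $p$ divides $|\beta|^2$, the bracket is absent. Therefore
\[
Z(s_1,s_2)=Z_\tau(s_1,\psi)Z_\tau(s_2,\overline\psi)\,\frac{\zeta(s_1+s_2)}{\zeta(s_1+s_2-4i\tau)}\,Z^*(s_1,s_2),
\]
where $Z^*$ is holomorphic in this region and
\[
Z^*\ll Y^2\,\mathfrak w(\beta)\prod_{p\mid q}\Big(1+\frac Cp\Big),\qquad \mathfrak w(\beta):=\prod_{p\,\mid\,|\beta|^2,\ p\,\nmid\,q}\Big(1+\frac C{\sqrt p}\Big).
\]
The factor $Y^2$ absorbs a bounded amount from each prime involved in $\lambda$.

Move the contours to $s_1=\hf+\sigma+it_1$ and $s_2=\hf+\sigma-it_2$. This gives
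\[
T_\beta\ll\frac1{\sqrt X|\beta|}\iiint|\Upsilon(\tau)\widetilde V(\sigma+it_1)\widetilde V(\sigma+it_2)Z(s_1,s_2)|\,dt_1dt_2d\tau .
\]
On these lines the quotient of zeta-functions is
\[
\ll(1+|\tau|)(1+|t_1-t_2|)^2/(\sigma+|t_1-t_2|).
\]

It remains to sum over $\beta$. Let $\eta=1/\log\ell$, so that $|\beta|^{-1}\le H^{1/2-\eta}|\beta|^{-2+2\eta}$. For the $\beta$ belonging to a given $\psi$, every $p\mid q$ divides $|\beta|^2$. Any other $p$ dividing $|\beta|^2$ does so at least twice. Hence
\[
\sum_\beta\frac{\mathfrak w(\beta)}{|\beta|^{2-2\eta}}\prod_{p\mid q}\Big(1+\frac Cp\Big)\ll q^{-1+\eta}\prod_{p\mid q}(1+Cp^{-1+\eta})\ll q^{-1+\eta}(\log\ell)^C .
\]
Now sum over $\psi$ by Cauchy's inequality, Lemma \ref{Zmean} and partial summation; note that $9H\le Q$. The non-principal $\beta$ contribute
\[
\ll Y^2(H/X)^{1/2}\ell^\varepsilon\mathcal B\,\mathcal I(V)=Y^4N^2X^{-1}\ell^\varepsilon\mathcal B\,\mathcal I(V).
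\]
Summing over $\lambda$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop1}}

We show that $\mathcal B\ll\ell^{1+\varepsilon}$. Let $R\le Q$, $t\in\mathbb R$ and $T=1+|t|$. The convexity bound suffices if $R\le4\ell^2$ or $T\ge R$, so we exclude these cases.

Put $N_j=2^j\sqrt R/\ell$. Take a smooth partition of unity $\sum_{j\ge0}U_j=1$ on $[1,\infty)$. Here $U_j$ is a dyadic bump supported in $[N_j/4,N_j]$ for $j\ge1$. The function $U_0$ is supported in $[\frac14,N_0]$ and equals $1$ on $[1,N_0/2]$.

Insert this partition in the approximate functional equation \cite[Theorem 5.3]{IK}, with the test function $e^{u^2}$. In the $j$-th piece, write the weight as a Mellin integral on the line $\operatorname{Re}u=c_j$. We take $c_j=2\sigma$ if $N_j\le\sqrt{RT}$, and $c_j=10$ otherwise. Stirling's formula gives, for all $\chi\in\FF(R)$,
\begin{equation}\label{afe}
|L(\hf+\sigma+it,\chi)|\ll\sum_\pm\sum_{j\ge0}\int\Big|\sum_n\frac{\chi(n)}{\sqrt n}V_j(n)\Big|\frac{e^{-(t'-t)^2/2}}{\sigma+|t'-t|}\,dt',
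\end{equation}
where $V_j(y)=U_j(y)\,y^{\pm\sigma-it'}(\sqrt{RT}/y)^{c_j}$ does not depend on $\chi$.

Put $r_j=\min(1,\sqrt{RT}/N_j)^9$ and $T'=1+|t'|$. We have $\|V_j\|_\infty\ll r_j$. For $j\ge1$ we have $\widetilde V_j(\sigma+it_1)\ll r_j(1+|t_1-t'|)^{-10}$, and for $j=0$ there is an extra factor $(\sigma+|t_1-t'|)^{-1}$. Also, the functions $x(n)$ with $n$ cube-free are orthonormal. It follows that
\[
\begin{aligned}
&\|A_{V_0}\|_\Omega^2\ll\ell,&&\mathcal I(V_0)\ll\ell^{1+\varepsilon}T'^4,\\
&\|A_{V_j}\|^2_\Omega\ll r_j^2,&&\mathcal I(V_j)\ll r_j^2\ell^\varepsilon T'^4\qquad(j\ge1).
\end{aligned}
\]
The same bounds hold for the dilates $V_j(d\,\cdot)$ with $d\ge1$.

As Dirichlet series,
\[
L(s,\chi)=(1-\chi(3)3^{-s})^{-1}\prod_{p\mid q}(1-p^{-3s})\cdot\E^*L(s,x_\chi).
\]
So the sum over $n$ in \eqref{afe} is at most $\sum_dd^{-1/2}\E^*|A_{V_j(d\,\cdot)}(x_\chi)|$ in absolute value. Here $d$ runs over the products of a cube and a power of $3$, and $\sum d^{-1/2}$ converges.

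For each of these functions $V=V_j(d\,\cdot)$, we apply Lemmas \ref{inflate} and \ref{main} with $M=1$ and $X=RP^2$. Provided that $9N_j^4\le QRP^2$, we obtain
\[
\frac1R\sum_{\chi\in\FF(R)}\E^*|A_V(x_\chi)|^2\ll\log P\,\Big(P\|A_V\|^2_\Omega+\frac{N_jr_j^2}{\sqrt R}+\frac{N_j^2}{RP}\ell^\varepsilon\mathcal B\,\mathcal I(V)\Big).
\]
For $j=0$ take $P=2$. The bound is then $\ll\ell+\ell^{-1+\varepsilon}\mathcal BT'^4$. For $j\ge1$ put $\lambda_j=\max(1,N_j^2/R)$ and take $P=\ell^{1/2}\lambda_j^2$. The bound is then
\[
\ll r_j^2\big(\ell\lambda_j^3+\ell^{-1/2+\varepsilon}\lambda_j^{-1/2}\mathcal BT'^4\big).
\]
Both choices satisfy the proviso.

We have $\sum_j r_j\lambda_j^{3/2}\ll T^{3/2}\log\ell$ and $\sum_j\lambda_j^{-1/4}\ll\log\ell$. Minkowski's inequality in \eqref{afe} therefore yields
\[
\mathcal B\ll\ell^{1+\varepsilon}+\ell^{-1/2+\varepsilon}\mathcal B .
\]
Since $\mathcal B$ is finite and $Q$ is large, the proposition follows.

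\section{Proofs of Propositions \ref{prop2} and \ref{prop3}}

\subsection{The mollifier on $\Omega$}

For $\operatorname{Re}s\ge\hf$ let $L_i(s)=\prod_{y_{i+1}<p\le y_i}(1-x(p)p^{-s})^{-1}$. Both $\log L_i(s)$ and $S_i$ are sums of independent terms of size $O(p^{-1/2})$ and mean $O(p^{-3/2})$, and $\sum1/p\ll1$ over each block. By Hoeffding's inequality they have uniformly Gaussian tails. In particular,
\begin{equation}\label{gauss}
\E_\Omega|S_i|^\kappa\le(C\kappa)^{\kappa/2}.
\end{equation}
We also have
\begin{equation}\label{taylor}
|E_\kappa(z)e^{-z}-1|\le e^{2|z|}|z|^\kappa/\kappa!.
\end{equation}
H\"older's inequality now gives
\begin{equation}\label{trunc}
\big\|L_i(s)\big(E_{\kappa_i}(S_i)-e^{S_i}\big)\big\|_\Omega\ll e^{-\kappa_i}.
\end{equation}
This remains true if $L_i(s)$ is omitted, or if $S_i$ is replaced by $S_i/2$. Distinct blocks are independent, so Mertens' estimate shows that
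\begin{equation}\label{norms}
\Big\|\prod_{J\le i<j}E_{\kappa_i}(S_i)\Big\|_\Omega^2\ll e^{j-J},\quad \|M_j\|_\Omega^2\ll\ell,\quad\Big\|\prod_{i\ge J}E_{\kappa_i}(S_i/2)\Big\|_\Omega^2\ll\ell^{1/4}.
\end{equation}

\begin{lemma}\label{haar}
For $J\le j\le J^*$ we have $\|D_hM_j\|_\Omega^2\ll(1+a)^4e^j\mathcal J_j(h)$. Here $h$ may be any function of class $C^{10}$ with compact support, or any function such that $h(v)e^v$ is Schwartz.
\end{lemma}

\begin{proof}
In $L^2(\Omega)$ we have
\begin{equation}\label{inv}
D_h(x)=\frac1{2\pi}\int\widehat h(\xi)L\Big(\frac12+\frac{1+i\xi}\ell,x\Big)d\xi.
\end{equation}
Let $s_\nu=\hf+(1+i\xi_\nu)/\ell$. Put $\theta=\max(e^{-j},1/\ell)\le u_j$ and $y=Q^\theta$. The mean of $L(s_1,x)\overline{L(s_2,x)}|M_j|^2$ factors into a contribution from $p>y_j$ and a contribution from the blocks.

With $z=s_1+\overline{s_2}-1$, the primes $p>y_j$ contribute
\[
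\ll|\zeta(1+z)|\prod_{p\le y}|1-p^{-1-z}|\ll\frac{(1+|z|\log y)^4}{|z|\log y}\ll\frac{e^j(1+\theta|\xi_1-\xi_2|)^4}{1+|\xi_1-\xi_2|}.
\]
For the blocks we use Cauchy's inequality. By \eqref{trunc},
\[
\prod_{i\ge j}\|L_i(s_\nu)E_{\kappa_i}(S_i)\|_\Omega^2\ll\exp\Big(\sum_{p\le y}|p^{-s_\nu}-p^{-1/2-\delta}|^2\Big)\ll(1+a)^4(1+\theta|\xi_\nu|)^4.
\]
In both estimates we used $|p^{-z_1}-p^{-z_2}|\le\min(2,|z_1-z_2|\log p)$, which holds when $\operatorname{Re}z_1,\operatorname{Re}z_2\ge0$. Integrating over $\xi_1$ and $\xi_2$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop2}}

Apply Lemma \ref{main} with $V(y)=h(\log y/\ell)$, $N=Q^{1/2-u_j}$, $M=M_j$ and $X=Q$. Both $\mathcal I(V)$ and $\|V\|_\infty^2$ are $\ll\ell\mathcal J_j(h)$. Since $Y_j^6\le Q^{u_j/2}$ and $\mathcal B\ll\ell^2$, the second term in that lemma is
\[
\ll\ell^5Q^{-u_j/2}\mathcal J_j(h)\ll\mathcal J_j(h).
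\]
The first term is bounded by Lemma \ref{haar}. This proves the proposition.

\subsection{Proof of Proposition \ref{prop3}}

Put $N=Q^{1/2-u_J}$ and $Y=Y_J$. The function $D_hM_J$ has level $NY\le Q^{1/2-u_J/2}$. By \eqref{star}, a non-trivial character of $\Omega$ gives a periodic function of $n$ with mean zero on our set of $n$. Hence, by \eqref{periodic} and \eqref{wiener}, the first sum equals $\E_\Omega[D_hM_J]\sum'1+O(1)$.

Let $s=(1+i\xi)/\ell$. By \eqref{trunc} and independence,
\[
\E_\Omega[L(\hf+s,x)M_J]=\prod_{p\le y_J}(1-p^{-3/2-2s})\prod_p(1-p^{-3/2-3s})^{-1}+O(e^{-\kappa_J}).
\]
The product is bounded, and it tends to $1$ for each fixed $\xi$. The first assertion now follows from \eqref{inv}.

For the second assertion we use an estimate of Baier and Young \cite[Lemma 3.3]{BY}, which rests on the work of Patterson and of Heath-Brown and Patterson. We need it only for the integers $3^{2i}\Pi^3l$, with $l$ cube-free and prime to $3$. In this case it reads
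\[
{\sum_n}'\,\frac{g(n)}{|n|}\Big(\frac3n\Big)_3^i\,\overline{\Big(\frac ln\Big)_3}\ll_{\Pi,\varepsilon}Q^{1/2+\varepsilon}l^{1/2}+Q^{5/6}l^{-1/3+\varepsilon}.
\]
Let $\lambda$ be a character of level $Y$. By \eqref{star} and cubic reciprocity, $\E^*\overline{x_n(m)}\lambda(x_n)$ equals $\overline{(\frac ln)_3}$ for a cube-free $l$. If $m_0$ is the cube-free part of $m$, then $m_0Y^{-4}\le l\le mY^2$. Summing over $m\le N$ and over $\lambda$, and using \eqref{wiener} and \eqref{norms}, we obtain the bound
\[
Q^{1/2+\varepsilon}NY^2+Q^{5/6+\varepsilon}N^{1/6}Y^3=o(Q).
\]
This proves the proposition.

\section{Completing the Proofs of Theorems \ref{th1} and \ref{th2}}

In this section, functions on $\Omega$ are evaluated at $x_\chi$ unless we say otherwise.

\subsection{Error terms}

Put $\Xi(s)=(q/\pi)^{-1/4}\Lambda(\hf+s,\chi)$. Then $\Xi(-s)=\varepsilon_\chi\overline{\Xi(\overline s)}$, and
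\[
\Xi(s)=\gamma(s)Q^{s/2}L(\hf+s,x_\chi),
\]
where
\[
\gamma(s)=\Big(\frac q{\pi Q}\Big)^{s/2}\Gamma\Big(\frac14+\frac s2\Big)\Big(1-\frac{\chi(3)}{3^{1/2+s}}\Big)^{-1}\prod_{p\mid q}\Big(1-\frac{x_\chi(p)}{p^{1/2+s}}\Big).
\]
Let $\rho=(Q/q)^{1/100}\prod_{p\mid q}(1+p^{-1/4})$. For $0\le\operatorname{Re}s\le1$, both $\gamma(s)$ and $\gamma'(s)$ are $\ll\rho(1+|s|)^{-10}$. Also $|\gamma(0)|,|\gamma(\delta)|\gg1/\rho$. A squarefree integer $d$ with $r$ prime factors divides $q$ with probability $O(2^r/d)$, and it follows that $\E\rho^6\ll1$.

Define
\[
\mathcal L=\int\frac{|L(\hf+\sigma+it,x_\chi)|}{|\sigma+it|(1+|t|)^4}\,dt,\qquad \mathcal R=\ell^{-4/5}\rho^2\mathcal L\,|M_J|.
\]
On the line of integration, $L(\cdot,x_\chi)\ll\rho|L(\cdot,\chi)|$. So Proposition \ref{prop1} gives $\E[\rho^2\mathcal L]\ll\ell^{1/2+\varepsilon}$. Cauchy's formula on the line $\operatorname{Re}s'=\sigma$, with the kernel $(2+s'-s)^{-10}(s-s')^{-1}$, gives
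\begin{equation}\label{cauchy}
L(\hf+s,x_\chi)\ll(1+\ell|s|)^5\mathcal L\qquad(2\sigma\le\operatorname{Re}s\le1).
\end{equation}

Let $\mathcal G$ be the event that $|S_j|\le\kappa_j/10$ for all $j\ge J$. By \eqref{short} and \eqref{gauss},
\begin{equation}\label{good}
\PP(\mathcal G^c)\ll e^{-\kappa_J}.
\end{equation}
On $\mathcal G$, the inequality \eqref{taylor} shows that
\begin{equation}\label{Mexp}
M_J=\big(1+O(e^{-\kappa_J})\big)\exp\Big(\sum_{j\ge J}S_j\Big),\qquad |M_J|\ll\prod_{j\ge J}|E_{\kappa_j}(S_j/2)|^2.
\end{equation}
Thus $\E[1_{\mathcal G}|M_J|]\ll\ell^{1/4}$ by \eqref{short} and \eqref{norms}. Cauchy's inequality then gives
\begin{equation}\label{R}
\E[1_{\mathcal G}\mathcal R^{1/2}]\ll\ell^{-1/50}.
\end{equation}

\subsection{Sums of length $\sqrt Q$}

Call a continuous function $f$ on $[-1/\ell,\infty)$ \emph{admissible} if it vanishes on $[\hf,\infty)$ and is of class $C^{10}$ on $[-1/\ell,\hf]$. Let $\|f\|$ be its $C^{10}$-norm on the latter interval.

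Fix a smooth even function $\phi\ge0$, supported in $[-1,1]$ and of integral $1$. Put
\[
W(s)=\int\phi(r)e^{rs}dr,\qquad \widetilde f(v)=\int f(v-r/\ell)\phi(r)\,dr\quad(v\ge0),\qquad D[f]=D_{\widetilde f}.
\]
We extend $\widetilde f$ to a $C^{10}$ function that vanishes for $v\le-1$ and has derivatives $O(\|f\|)$ for $v\le0$. The extension does not affect $D[f]$.

Fix a smooth function $\varpi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\varpi_j(v)=\varpi((\hf-v)/u_j)$.

\begin{lemma}\label{split}
Let $f$ be admissible and let $h=\widetilde f\varpi_J$. Then $\widehat h(\xi)\ll\|f\|(1+|\xi|)^{-2}$, and
\[
D[f]M_J=D_hM_J+\mathcal T+O(\|f\|\mathcal R),
\]
where
\[
\mathcal J_J(h)\ll\|f\|^2,\qquad \E|\mathcal T|\ll(1+a)^2e^{-J/2}\|f\|.
\]
In particular,
\begin{equation}\label{weak}
\E\big[1_{\mathcal G}|D[f]M_J|^{1/2}\big]\ll(1+a)e^{J/4}\|f\|^{1/2}.
\end{equation}
\end{lemma}

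\begin{proof}
We may assume that $\|f\|=1$. Write $\widetilde f=h+\sum_{J<j\le J^*}h_j+h^*$, where $h_j=\widetilde f(\varpi_j-\varpi_{j-1})$. Since $f(\hf)=0$, we have $\widetilde f(v)\ll|\hf-v|+1/\ell$. Integration by parts gives
\[
\widehat h(\xi)\ll\frac{(1+u_J|\xi|)^{-8}}{(1+|\xi|)^2},\qquad \widehat{h_j}(\xi)\ll\frac{u_j^2}{(1+u_j|\xi|)^{10}},\qquad \widehat{h^*}(\xi)\ll\frac{\ell^{-9/5}}{(1+|\xi|/\ell)^{10}}.
\]
Hence $\mathcal J_J(h)\ll1$ and $\mathcal J_j(h_j)\ll ju_j^3$. The formula \eqref{inv} holds at $x_\chi$ by a shift of contour, so $D_{h^*}\ll\ell^{-4/5}\mathcal L$.

Put $\mathcal T=\sum_jD_{h_j}M_J$, and factor $M_J=M_j\prod_{J\le i<j}E_{\kappa_i}(S_i)$. Cauchy's inequality, Proposition \ref{prop2}, \eqref{short} and \eqref{norms} give
\[
(\E|D_{h_j}M_J|)^2\ll(1+a)^4\,ju_j^3e^j\cdot e^{j-J}\ll(1+a)^4\,je^{-j/4}e^{-J}.
\]
Summing the square roots over $j$ gives the bound for $\mathcal T$. Finally, \eqref{weak} follows from Proposition \ref{prop2} and \eqref{R}.
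\end{proof}

The next lemma shows that a sum with a rapidly decaying weight is mollified almost perfectly. Put $g_\xi(v)=e^{-(a+i\xi)v}(1-\varpi(10v))$.

\begin{lemma}\label{near}
Let $a$ be large, $J=\lfloor\frac45\log a\rfloor$ and $|\xi|\le a$. Then
\[
\E\Big|D[g_\xi]M_J-W\Big(\frac{a+i\xi}\ell\Big)\Big|^2\ll\frac{|\xi|}a+\exp(-a^{1/5}).
\]
\end{lemma}

\begin{proof}
The function inside the absolute value has level $Q^{1/4}$. By \eqref{short} we may therefore work on $\Omega$. With $s=(a+i\xi)/\ell$ we have
\[
D[g_\xi]=W(s)L(\hf+s,x)-D_{h_0},
\]
where $h_0$ is obtained by smoothing $e^{-(a+i\xi)v}\varpi(10v)$. We have $\widehat{h_0}(\xi')\ll e^{-a/11}(1+|\xi'|)^{-10}$, so $D_{h_0}M_J$ is negligible by Lemma \ref{haar}.

Note that $\kappa_J\ge a^{1/5}$ and $\delta\log y_J\ge a^{1/5}$. Thus $\sum_{p>y_J}p^{-1-2\delta}\ll\exp(-2a^{1/5})$, and this also bounds the mean square distance from $1$ of the Euler product over $p>y_J$.

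For $p\le y_J$ put
\[
b_p=\frac{1-x(p)p^{-1/2-\delta}}{1-x(p)p^{-1/2-s}},\qquad \Delta_p=\frac{|\xi|\log p}{\ell\,p^{1/2+\delta}}.
\]
Both $\E_\Omega b_p$ and $\E_\Omega|b_p|^2$ are $1+O(\Delta_p^2+\Delta_p/p)$, and $\sum_p(\Delta_p^2+\Delta_p/p)\ll|\xi|/a$. Hence $\|\prod b_p-1\|_\Omega^2\ll|\xi|/a$. By \eqref{trunc} and independence, $M_J\prod_{i\ge J}L_i(\hf+s)$ differs from $\prod b_p$ by $O(e^{-\kappa_J})$ in norm. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th1}: positivity of $P_k$}

Fix $k\ge1$, and let $f_k(v)=\max(0,1-2v)^k$. By Cauchy's formula and the functional equation,
\[
(2/\ell)^k\,\Xi^{(k)}(0)=I+(-1)^k\varepsilon_\chi\overline I,\qquad I=\frac{(2/\ell)^kk!}{2\pi i}\int_{(\sigma)}\frac{\Xi(s)}{s^{k+1}}\,ds .
\]
We have
\begin{equation}\label{gam}
\gamma(s)=\gamma(0)W(s)+O\big(\rho|s|(1+|s|)^{-10}\big).
\end{equation}
Consequently $I=\gamma(0)D[f_k]+O_k(\rho\mathcal L/\ell)$. Put $\varepsilon^*=(-1)^k\varepsilon_\chi\overline{\gamma(0)}/\gamma(0)$. We have shown that
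\begin{equation}\label{vanish}
\Lambda^{(k)}(\hf,\chi)=0\quad\Longrightarrow\quad\big(D[f_k]+\varepsilon^*\overline{D[f_k]}\big)M_J\ll_k\mathcal R.
\end{equation}

Take $a=0$, let $J$ be a large constant, and let $h=\widetilde{f_k}\varpi_J$. In the rest of this subsection, implied constants may depend on $k$ but not on $J$. Put
\[
\mathcal Z=(D_h+\varepsilon^*\overline{D_h})M_J .
\]
By Proposition \ref{prop2} we have $\E|\mathcal Z|^2\ll e^J$.

If $\Lambda^{(k)}(\hf,\chi)=0$, then $\mathcal Z\ll|\mathcal T|+\mathcal R$ by \eqref{vanish} and Lemma \ref{split}. By \eqref{good} and \eqref{R}, we have $\mathcal R\le\ell^{-1/50}$ outside an event of probability $O(e^{-\kappa_J})+o(1)$. On that event we use Cauchy's inequality. For large $Q$ this gives
\begin{equation}\label{small}
\sum_{\substack{\chi\in\FF(Q)\\ \Lambda^{(k)}(1/2,\chi)=0}}\E^*|\mathcal Z|\ll Qe^{-J/2}.
\end{equation}

Now let $z=e^{4J}$ and $\Pi=\prod_{p\le z}p$. Mertens' estimate in $\OO$ gives $\sum'1\gg Q/J$. Let $\sum''$ be the part of $\sum'$ in which $n$ is squarefree and has no rational prime factor, so that $n=\alpha_\chi$ for some $\chi\in\FF(Q)$. The omitted $n$ number $O(Q/z)$. For the remaining $n$,
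\[
\varepsilon^*=(-1)^k\frac{g(n)}{|n|}\cdot\frac{\sqrt3-(\frac3n)_3}{\sqrt3-\overline{(\frac3n)_3}}+O\Big(\min\Big(1,\sum_{p\mid q,\ p>z}p^{-1/2}\Big)\Big).
\]
The error term has mean square $O(z^{-1/2})$. The second quotient is a linear combination of powers of $(\frac3n)_3$.

We handle the error term and the omitted $n$ by Cauchy's inequality and Proposition \ref{prop2}, at a total cost of $O(Qe^{J/2}z^{-1/4})$. Since $h(0)=1+o(1)$, Proposition \ref{prop3} gives
\[
{\sum}''\,\E^*\mathcal Z={\sum}'\,1+O(Qe^{-J/2})
\]
for large $Q$.

Compare this with \eqref{small}, and fix $J$ sufficiently large. The characters with $\Lambda^{(k)}(\hf,\chi)\ne0$ then contribute $\gg Q/J$ to $\sum\E^*|\mathcal Z|$. By Cauchy's inequality there are $\gg QJ^{-2}e^{-J}$ of them. Thus $P_k>0$.

\subsection{Proof of Theorem \ref{th1}: large $k$}

Fix a large $k$, and take $a=2k$ and $J=\lfloor\frac45\log a\rfloor$. We have
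\[
f_k(v)=\int e^{-(a+i\xi)v}d\mu(\xi),\qquad d\mu(\xi)=\frac{2^kk!}{2\pi}\,\frac{e^{(a+i\xi)/2}}{(a+i\xi)^{k+1}}\,d\xi .
\]
The measure $\mu$ has total mass $1$, and $|d\mu|\ll k^{-1/2}(1+\xi^2/a^2)^{-(k+1)/2}d\xi$. So $f_k$ differs from $\int_{|\xi|\le a}g_\xi\,d\mu$ by an admissible function of norm $O(e^{-ck})$.

By Lemma \ref{near}, \eqref{weak}, \eqref{good} and \eqref{R}, there is an event of probability $O(k^{-1/4})+o(1)$ outside which $\mathcal G$ holds, $\mathcal R=o(1)$ and
\[
D[f_k]M_J=1+O(k^{-1/8}).
\]
If in addition $\Lambda^{(k)}(\hf,\chi)=0$, then \eqref{vanish} gives
\begin{equation}\label{phase}
\varepsilon^*M_J/\overline{M_J}=-1+O(k^{-1/8}).
\end{equation}

Put $s_j(\alpha)=\E^*\operatorname{Im}S_j(x_\alpha)$. This is $\operatorname{Im}S_j(x_\alpha)$ with the primes dividing $|\alpha|^2$ omitted. It has the form $\sum_pc_p\operatorname{Im}\chi_\alpha(p)$ with $c_p\ll p^{-1/2}$. By \eqref{Mexp}, the contributions of the primes $p\mid q$ to the arguments of $\varepsilon^*$ and of $M_J/\overline{M_J}$ cancel up to $O_k(\rho/\ell)$. This error is $o(1)$ with probability $1-o(1)$. Raising \eqref{phase} to the sixth power and using \eqref{root}, we find that
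\[
\Theta(\alpha):=\frac\alpha{\overline\alpha}\exp\Big(12i\sum_{j\ge J}s_j(\alpha)\Big)
\]
lies within $O(k^{-1/8})$ of one of twelve fixed points when $\alpha=\alpha_\chi$.

By Weyl's criterion it now suffices to show, for each integer $m\ne0$ and each $G\in C_c^\infty(0,\infty)$, that
\begin{equation}\label{weyl}
\frac1Q\sum_{\alpha\ne0}G(|\alpha|^2/Q)\,\Theta(\alpha)^m\ll_{m,G}e^{-\kappa_J}+o(1).
\end{equation}
Replace $\exp(12im\sum s_j)$ by $\prod_jE_{\kappa_j}(12ims_j)$. By Taylor's theorem and Jensen's inequality, the error is at most
\[
\E^*\prod_{j\ge J}\Big(1+\frac{(12m\operatorname{Im}S_j(x_\alpha))^{\kappa_j}}{\kappa_j!}\Big)-1.
\]
By Lemma \ref{poisson} and \eqref{gauss}, this contributes $O_{m,G}(e^{-\kappa_J})$.

The product $\prod_jE_{\kappa_j}(12ims_j)$ is a combination of periodic functions of $\alpha$ that are bounded by $1$ and have periods at most $Y_J$. The coefficients have total size $O_m(Q)$. The function $G(|z|^2)(z/\overline z)^m$ has integral zero, so \eqref{periodic} shows that the product contributes $o(1)$. This proves \eqref{weyl}, and completes the proof of Theorem \ref{th1}.

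\subsection{Proof of Theorem \ref{th2}}

By Jensen's formula the order of vanishing is $O(\ell)$. We may therefore assume that $k$ is large and that $k\le\ell/10$. Take $a=k/10$ and $J=\lfloor\frac45\log a\rfloor$. Put
\[
K_m(s)=\frac{(\delta/s)^m}{s-\delta},\qquad K_m^-(s)=K_m(-s).
\]
For each of the four kernels $K_1,K_1^-,K_k,K_k^-$, define
\[
I(K)=\frac1{2\pi i}\int_{(e\delta)}\Xi(s)K(s)\,ds,\qquad f_K(v)=\frac1{2\pi i}\int_{(e\delta)}Q^{(1/2-v)s}K(s)\,ds .
\]
Suppose that $\Xi$ vanishes to order at least $k$ at $0$. Then $\Xi\cdot(K_1-K_k)$ is entire. Moving the contour to $\operatorname{Re}s=-e\delta$ and using the functional equation, we obtain
\begin{equation}\label{four}
|I(K_1)|\le|I(K_1^-)|+|I(K_k)|+|I(K_k^-)|.
\end{equation}

For each kernel on the right we claim that $f_K$ is admissible, and that
\begin{equation}\label{IK}
\|f_K\|\ll k^{10},\qquad I(K)=\gamma(0)D[f_K]+O(k^6\rho\mathcal L/\ell).
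\end{equation}
For $K_k$ and $K_k^-$ we have $|Q^{s/2}K(s)|\ll|e\delta/s|^k/|s|$ on the line of integration. The claim then follows from \eqref{gam} and \eqref{cauchy}. For $K_1^-$ we have $f_K(v)=1-e^{-a(1/2-v)}$ when $v\le\hf$, and we apply \eqref{gam} on the line $\operatorname{Re}s=\sigma$.

In $I(K_1)$ we replace $\gamma(s)$ by $\gamma(\delta)W(s)/W(\delta)$. The difference vanishes at $s=\delta$, so its contribution can be moved to $\operatorname{Re}s=\sigma$, where it is $O(\rho\delta\mathcal L)$. Also $f_{K_1}=e^{a/2}f$, where $f(v)=e^{-av}-e^{-a/2}$ for $v\le\hf$. Hence \eqref{four} and \eqref{IK} imply that
\begin{equation}\label{contra}
|D[f]M_J|\ll e^{-a/2}\Big(\rho^2\sum_{K=K_1^-,K_k,K_k^-}|D[f_K]M_J|+k^6\mathcal R\Big).
\end{equation}

On the other hand, $\|f-g_0\|\ll e^{-a/11}$ and $W(\delta)\ge1$. Apply Markov's inequality with Lemma \ref{near}, \eqref{weak} and \eqref{R}, and recall \eqref{good} and the bound $\E\rho^6\ll1$. Outside an event of probability $O(\exp(-a^{1/5}))$, we find that
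\[
|D[f]M_J|\ge\hf,\qquad\rho\le e^{a/20},\qquad\mathcal R\le e^{a/10},\qquad|D[f_K]M_J|\le e^{a/10}
\]
for the three kernels in \eqref{contra}. For large $k$ these inequalities contradict \eqref{contra}. A zero of order at least $k$ therefore has probability $O(\exp(-(k/10)^{1/5}))$. This completes the proof of Theorem \ref{th2}.

\end{document}
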